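\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Singularity links are universally tight in every dimension}
\author{Claude}
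\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the link of an isolated complex singularity of any dimension is universally tight, extending the theorem of Lekili and Ozbagci on surface singularities. The same holds for the smooth part of the link of a non-isolated singularity. We also show that every closed strictly pseudoconvex CR manifold of dimension at least five is universally tight, which is false in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)\subset(\C^N,0)$ be a reduced complex analytic germ of pure dimension $n\ge 2$. Its \emph{link} is its intersection with a sufficiently small sphere around the origin. Away from the singular set of $X$ the link is a manifold of dimension $2n-1$, on which the complex tangencies form the \emph{canonical} contact structure $\xi_{can}$. If the singularity is isolated, the link is a closed contact manifold. The contact manifolds obtained in this way are called \emph{Milnor fillable} \cite{cnp}.

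A contact manifold is \emph{tight} if it contains no overtwisted disc, understood in higher dimensions in the sense of Borman, Eliashberg and Murphy \cite{bem}. It is \emph{universally tight} if the universal cover of each component is tight; all other covers are then tight as well. Lekili and Ozbagci \cite{lo} proved that Milnor fillable $3$-manifolds are universally tight. They cut the link into Seifert fibered pieces and apply Colin's gluing theorem, so their argument is confined to dimension three. This leaves the following question.

\medskip
\emph{Is $\xi_{can}$ universally tight for every singularity, whatever its dimension?}
\medskip

The usual sources of tightness do not settle it. A resolution of an isolated singularity provides a symplectic filling, so the link itself is tight \cite{nie,ssz}. But covers of the link need not extend over a resolution, as lens spaces already show. For $n\ge3$ a Stein filling would have the same fundamental group as its boundary, but there are links with no Stein filling \cite{pp}. Finite covers cannot be expected to suffice either, because Kapovich and Koll\'ar \cite{kk} realized every finitely presented group as the fundamental group of a $5$-dimensional link. As far as we know, the question has been open for every $n\geq 3$.

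We answer it affirmatively, with no restriction on the germ (Theorem~\ref{main}). The singularity need not be isolated or normal, and any proper analytic subgerm may be removed together with the singular set. For $n\ge3$ the small sphere may moreover be replaced by any regular level set of a strictly plurisubharmonic exhaustion of a Stein space. It follows that all closed strictly pseudoconvex CR manifolds of dimension at least five are universally tight (Corollary~\ref{cr}). These last two statements fail for $n=2$, by examples of Gompf \cite{gompf}.

The proof uses the singular space itself as a filling. An overtwisted disc in a cover of the link yields, by a theorem of Murphy \cite{mur}, a closed exact Lagrangian in the product of $\C^2$ with a cover of the smooth part of $X$. We exclude this by Gromov's argument \cite{gro}, in a formulation with analytic discs similar to Alexander's \cite{ale}. The difficulty is that discs in the smooth part, which lift to the cover, may converge to a disc through the singular set, which does not. The main point of the paper is that such limits occur in real codimension two.

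For the complement of a complex hypersurface in a smooth manifold, positivity of intersections keeps Gromov's discs away from the hypersurface; this was exploited by Mohnke \cite{moh}. We have no such positivity, and use a finite-dimensional local model for the space of discs in $X$ instead. The model is an analytic counterpart of the theorem of Grinberg--Kazhdan \cite{gk} and Drinfeld \cite{dri} on formal arcs, and the use of Weierstrass division in its construction follows Drinfeld. Spaces of holomorphic curves were treated as Banach analytic sets of finite codimension by Ivashkovich and Shevchishin \cite{is}. We need no virtual techniques.

All complex spaces are reduced and all contact structures are co-oriented. We write $d^c\phi=-d\phi\circ i$, and $\lambda_\st=d^c\|w\|^2$ on $\C^k$. Lagrangians are embedded, and $L$ is \emph{exact} for a Liouville form $\lambda$ if $\lambda|_L$ is exact.

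\section{Pseudoconvex implies universally tight}

Throughout the paper, $X$ is a closed analytic subset of pure dimension $n$ in an open set $\Omega\subset\C^N$, and $Z\subset X$ is a nowhere dense closed analytic subset containing the singular points of $X$. Thus
\[
U=X\setminus Z
\]
is a complex manifold. We fix a function $\phi\in C^\infty(\Omega)$ which is \emph{strictly plurisubharmonic on $X$}. By this we mean that near each point of $X$, the function $\phi-\epsilon\|\cdot\|^2$ is plurisubharmonic on the smooth part of $X$ for some $\epsilon>0$. We put $\lambda=d^c\phi$, so that $d\lambda$ is a K\"ahler form on $U$.

For a real number $c$ let
\[
W=X\cap\{\phi\le c\},\qquad V=W\setminus Z,\qquad M=V\cap\{\phi=c\}.
\]
In this section we assume that $W$ is compact and that $\phi|_U$ has no critical point on $M$. Then $M$ is a manifold, possibly non-compact, with contact form $\lambda|_M$. We do not assume that $Z$ is transverse to the level set.

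\begin{theorem}\label{main}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] If $0\in X$, $\phi=\|\cdot\|^2$ and $c>0$ is sufficiently small, then $M$ is universally tight. In particular, this holds for Milnor fillable contact manifolds of all dimensions.
\item[(b)] If $X$ is Stein and $n\ge3$, then $M$ is universally tight.
\item[(c)] In all cases, $\pi^{-1}(M)$ is tight for every covering $\pi\colon\wt V\to V$.
\end{enumerate}
\end{theorem}

We deduce this from the following result, which is proved in Sections~\ref{discs} and~\ref{lagr}.

\begin{theorem}\label{noexact}
Suppose that $\phi|_X$ is an exhaustion function. Let $\pi\colon\wt U\to U$ be any covering and let $k\ge1$. Then $(\wt U\times\C^k,\ \pi^*\lambda+\lambda_\st)$ contains no closed exact Lagrangian.
\end{theorem}

The connection with overtwistedness comes from two known theorems. The special plastikstufe that appears in them only serves to pass from the first to the second, so we omit its definition.

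\begin{theorem}[{\cite[Theorem 1.1]{cmp}}]\label{cmp}
Let $Y$ be a contact manifold of dimension $2m-1\ge5$, and let $\alpha_\ot$ be any overtwisted contact form on $\R^3$. The following are equivalent: $Y$ is overtwisted; $(\R^3\times\C^{m-2},\ker(\alpha_\ot+\lambda_\st))$ has a contact embedding into $Y$; $Y$ contains a small plastikstufe with spherical core and trivial rotation.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{mur}}]\label{murphy}
Let $(Y,\ker\alpha)$ be a contact manifold of dimension at least $7$ containing a small plastikstufe with spherical core and trivial rotation. Then every Lagrangian embedding of a closed manifold into $(\R\times Y,d(e^s\alpha))$ is smoothly isotopic to an exact Lagrangian embedding.
\end{theorem}

Theorem~\ref{murphy} is a direct application of the $h$-principle for Lagrangian caps \cite[Theorem 2.2]{em}. The standard Legendrian unknot in $Y$ is loose, and one caps off the Lagrangian disc that it bounds.

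\begin{lemma}\label{otlag}
If $(Y,\ker\alpha)$ is overtwisted, of dimension $2n-1\ge3$, then $(\R\times Y\times\C^2,\ e^s\alpha+\lambda_\st)$ contains a closed exact Lagrangian.
\end{lemma}

\begin{proof}
There are an overtwisted form $\alpha_\ot$ on $\R^3$ and an embedding $\iota\colon\R^3\times\C^{n-2}\to Y$ with $\iota^*\alpha=e^g(\alpha_\ot+\lambda_\st)$ for some function $g$. For $n=2$ take a neighborhood of an overtwisted disc, and for $n\geq 3$ use Theorem~\ref{cmp}. The map $(y,w)\mapsto(\iota(y),e^{g(y)/2}w)$ is then a contact embedding of $\R^3\times\C^{n}$ into $Y'=(Y\times\C^2,\ker(\alpha+\lambda_\st))$. By Theorem~\ref{cmp}, $Y'$ satisfies the hypothesis of Theorem~\ref{murphy}. Applying the latter to a Lagrangian torus in a Darboux ball gives a closed exact Lagrangian in the symplectization of $Y'$. Finally, $(s,y,w)\mapsto(s,y,e^{s/2}w)$ pulls back $e^s\alpha+\lambda_\st$ to $e^s(\alpha+\lambda_\st)$.
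\end{proof}

For part (b) we need a Lefschetz type statement. It is in the spirit of \cite{hl}; we include a proof because we have made no transversality assumption.

\begin{lemma}\label{lef}
If $X$ is Stein and $n\ge3$, then $\pi_1(M,y)\to\pi_1(V,y)$ is injective for every $y\in M$.
\end{lemma}

\begin{proof}
We push a given map $g\colon(D^2,\partial D^2)\to(V,M)$ into $M$, keeping its boundary fixed. By Cartan's Theorem A, near $W$ the set $Z$ is the zero set of a holomorphic map $f\colon X\to\C^r$. The function
\[
\psi=\log\|f\|^2-\sqrt{c-\phi}
\]
is continuous on $V$ and has compact superlevel sets. On $V\setminus M$ it is smooth and strictly plurisubharmonic. Choose a regular value $a<\min\psi\circ g$ and put $Q=\{\psi\ge a\}$.

Near $M$ let $\nu=\nabla\phi/|\nabla\phi|^2$. We have
\[
d\psi(\nu)=d\log\|f\|^2(\nu)+\frac1{2\sqrt{c-\phi}} .
\]
Since $Q$ is compact, there is $\eta>0$ such that $\nu$ is defined and $d\psi(\nu)>0$ on $Q\cap\{c-\eta\le\phi<c\}$. Perturb $\psi$ slightly near its critical points in $Q$ to make them nondegenerate, and extend $\nu$ from $Q\cap\{\phi\geq c-\eta\}$ to a gradient-like vector field for $\psi$ on $Q$.

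A forward trajectory starting in $Q$ stays in $Q$. It either reaches $M$ transversely in finite time or converges to a critical point. The critical points of a strictly plurisubharmonic function have index at most $n$, so their stable manifolds have dimension at most $n$. As $n+2<2n$, a small perturbation of $g$ relative to the boundary misses these stable manifolds. The flow then carries $g$ into $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with (c). Put $\wt M=\pi^{-1}(M)$, keep the names $\phi$ and $\lambda$ for the pullbacks, and let $\alpha=\lambda|_{\wt M}$. Suppose that $\wt M$ is overtwisted. By Lemma~\ref{otlag} there is a closed exact Lagrangian
\[
L\subset(\R\times O\times\C^2,\ e^s\alpha+\lambda_\st),
\]
where $O\subset\wt M$ is open and relatively compact.

The gradient of $\phi$ for the K\"ahler metric is the Liouville field of $\lambda$. For small $\eta>0$ its flow defines an embedding $\Phi\colon[-\eta,0]\times\overline O\to\wt V$ with $\Phi(0,y)=y$ and $\Phi^*\lambda=e^t\alpha$. The function $\hat\phi=\phi-\log(c-\phi)$ is a strictly plurisubharmonic exhaustion of $X\cap\{\phi<c\}$. On $[-\eta,0)\times O$ we have
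\[
\Phi^*d^c\hat\phi=e^{\sigma}\alpha,\qquad \sigma(t,y)=t+\log\Big(1+\frac1{c-\phi(\Phi(t,y))}\Big).
\]
Here $\partial_t\sigma>0$, and $\sigma\to\infty$ as $t\to0$. Using $\sigma$ as a coordinate in place of $t$, we obtain for large $T$ an embedding of $((T,\infty)\times O,\ e^s\alpha)$ into $(\wt V\setminus\wt M,\ d^c\hat\phi)$ which preserves the Liouville forms.

The map $(s,y,w)\mapsto(s+a,y,e^{a/2}w)$ multiplies $e^s\alpha+\lambda_\st$ by a constant, and for large $a$ it moves $L$ into $\{s>T\}$. Hence $(\wt V\setminus\wt M)\times\C^2$ contains a closed exact Lagrangian. This contradicts Theorem~\ref{noexact} for $X\cap\{\phi<c\}$ and $\hat\phi$, and proves (c).

Now take for $\wt V$ the union of the universal covers of the components of $V$. If each component of $M$ is $\pi_1$-injective in $V$, then the components of $\wt M$ are the universal covers of those of $M$. Thus (b) follows from (c) and Lemma~\ref{lef}.

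In (a) we may add the origin to $Z$ without changing $M$. For small $c$, the local conic structure theorem \cite{mil,bv} says that $\phi|_U$ has no critical point on $V$ and that $(W,W\cap Z)$ is homeomorphic to the cone over its intersection with the sphere. So $V\cong M\times(0,1]$, and (c) applies again.
\end{proof}

\begin{remark}\label{sharp}
The bound $n\ge3$ in (b) is sharp. Every Stein fillable contact $3$-manifold occurs as $M$ with $Z=\emptyset$, and some of these have overtwisted finite covers \cite{gompf}.
\end{remark}

\begin{remark}
For $n=2$, part (a) gives a proof of the theorem of \cite{lo} that uses neither the graph manifold structure of the link nor the residual finiteness of its fundamental group.
\end{remark}

\section{Discs in a singular space have a finite-dimensional model}\label{discs}

Let $\Delta\subset\C$ be the open unit disc. Let $\cH$ be the Sobolev space of functions $S^1\to\C$ with two derivatives in $L^2$. It is a separable Hilbert space and a Banach algebra. Let $\cA\subset\cH$ be the subalgebra of functions whose negative Fourier coefficients vanish. We identify these functions with their holomorphic extensions, which are of class $C^1$ on $\overline\Delta$.

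For a manifold $Y$, let $\cH(Y)$ be the Hilbert manifold of loops in $Y$ of the same Sobolev class. In the complex Hilbert manifold $\cL=\cH(U)$ consider the subsets
\[
\cD=\{u\in\cL\cap\cA^N: u(\overline\Delta)\subset X\},\qquad
\cD'=\{u\in\cD: u(\overline\Delta)\cap Z\ne\emptyset\}.
\]
For $u\in\cD$ the set $u^{-1}(Z)$ is finite, since it is analytic in $\Delta$ and stays away from $S^1$.

\begin{proposition}\label{model}
For every $u_0\in\cD$ there are a holomorphic map $p\colon X\to\C^n$ and a neighborhood $\mathcal U$ of $u_0$ in $\cL$ with the following properties.
\begin{enumerate}
\item The map $\ell\mapsto p\circ\ell$ is a biholomorphism of $\mathcal U$ onto an open subset $p(\mathcal U)$ of $\cH^n$.
\item There is a biholomorphism $p(\mathcal U)\cap\cA^n\cong B\times E$, where $B$ is a finite-dimensional ball and $E$ is a ball in a Hilbert space, which takes $p(\cD\cap\mathcal U)$ to $A\times E$ and $p(\cD'\cap\mathcal U)$ to $A'\times E$. Here $A'\subset A$ are closed analytic subsets of $B$.
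\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the projection.} Given $p$, let $R$ be the union of $Z$ and the critical set of $p|_U$. It is analytic in $X$, being the union of $Z$ and the support of the sheaf of relative differentials of $p$. Put $v_0=p\circ u_0$. We claim that $p$ can be chosen so that
\begin{enumerate}
\item[(i)] every point of $u_0(\overline\Delta)$ is isolated in its fiber of $p$;
\item[(ii)] $u_0(S^1)\cap R=\emptyset$;
\item[(iii)] $v_0(z)\notin p(R)$ for a dense set of $z\in\Delta$.
\end{enumerate}
A complex space of dimension $n$ whose points are separated by holomorphic functions has a holomorphic map to $\C^n$ with discrete fibers \cite{gra,gr}. Let $p_0$ be such a map on $X$, and take $p=p_0+\Lambda$ with $\Lambda\colon\C^N\to\C^n$ linear. By upper semicontinuity of the fiber dimension of $(x,\Lambda)\mapsto(p(x),\Lambda)$, condition (i) holds for all small $\Lambda$.

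For a fixed $x\in U$, those $\Lambda$ for which $x$ is critical form a complex hypersurface. As $x$ moves along the $C^1$ curve $u_0(S^1)$, these hypersurfaces sweep out a set of measure zero. So (ii) holds for almost all $\Lambda$.

Again fix $x\in U$. For $y\ne x$ the map $\Lambda\mapsto p(y)-p(x)$ is a submersion. By parametric transversality, for almost all $\Lambda$ the point $p(x)$ is a regular value of $p$ on $U\setminus\{x\}$ and on each stratum of $Z$. These strata have dimension less than $n$, so $p(x)\notin p(R)$ for almost all $\Lambda$. Applying this to countably many points $x=u_0(z)$ gives (iii).

Assertion (1) follows from (ii) and the inverse function theorem. We denote the inverse of the chart by $v\mapsto\ell_v$. Note that $p\circ u\in\cA^n$ for $u\in\cD$.

\emph{Step 2: a lifting criterion.} By (ii), $u_0^{-1}(R)$ is a finite set $\{z_1,\dots,z_m\}\subset\Delta$. By (i), $p$ restricts to a finite proper map $X_j\to O_j$ between neighborhoods of $u_0(z_j)$ and $v_0(z_j)$. The set $p(R\cap X_j)$ is analytic in $O_j$, and by (iii) it does not contain the germ of $v_0$ at $z_j$. After shrinking $O_j$ and $X_j$, we can therefore find a holomorphic function $\delta_j$ on $O_j$ which vanishes on $p(R\cap X_j)$ and is such that $\delta_j\circ v_0$ has an isolated zero at $z_j$, of order $d_j$ say. Over $O_j\setminus\delta_j^{-1}(0)$ the map $X_j\to O_j$ is a proper local biholomorphism, hence a covering.

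Choose disjoint closed discs $\Delta_j\subset\Delta$ centered at $z_j$, such that $u_0(\Delta_j)\subset X_j$ and $\delta_j\circ v_0$ has no other zero in $\Delta_j$. Put $\Delta^*=\overline\Delta\setminus\bigcup_j\operatorname{int}\Delta_j$.

From now on $v$ ranges over a small ball $\mathcal V$ around $v_0$ in $\cA^n$. By Rouch\'e's theorem, $\delta_j\circ v$ has exactly $d_j$ zeros in $\Delta_j$, all interior. Let $q(v)$ be the monic polynomial of degree $d=\sum d_j$ whose roots are all these zeros, with their multiplicities. It depends holomorphically on $v$, because the power sums of its roots are contour integrals.

Since $p$ is a local biholomorphism along $u_0(\Delta^*)$, the map $v|_{\Delta^*}$ has a unique lift $\hat v\colon\Delta^*\to U$ close to $u_0$. This lift depends continuously on $v$, is holomorphic in the interior, and equals $\ell_v$ on $S^1$. We claim that the following are equivalent:
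\begin{enumerate}
\item[($\alpha$)] $\ell_v\in\cD$;
\item[($\beta$)] $\ell_v\in\cA^N$;
\item[($\gamma$)] for each $j$, the loop $\hat v|_{\partial\Delta_j}$ extends to a continuous lift $\Delta_j\setminus q(v)^{-1}(0)\to X_j$ of $v$.
\end{enumerate}
Clearly ($\alpha$) implies ($\beta$). Assume ($\beta$), and let $u$ be the holomorphic extension of $\ell_v$. By the maximum principle $u$ is uniformly close to $u_0$. It agrees with $\hat v$ on $S^1$, and therefore on $\Delta^*$. The identity theorem gives $u(\overline\Delta)\subset X$ and $p\circ u=v$, and closeness to $u_0$ gives $u(\Delta_j)\subset X_j$. So ($\alpha$) and ($\gamma$) hold.

Assume ($\gamma$). The lifts in ($\gamma$) fit together with $\hat v$ to a lift of $v$ away from the roots of $q(v)$. This lift is holomorphic because $p$ is a local biholomorphism along it. By properness it maps $\Delta_j\setminus q(v)^{-1}(0)$ into a compact subset of $X_j$, so its singularities are removable. This gives ($\alpha$).

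\emph{Step 3: only $v$ modulo $q(v)$ matters.} Suppose that $v$ and $v'=v+q(v)h$ both lie in $\mathcal V$, where $h\in\cA^n$. We show that
\begin{equation}\label{inv}
q(v')=q(v),\qquad \ell_{v'}\in\cD\iff\ell_v\in\cD,\qquad \ell_{v'}\in\cD'\iff\ell_v\in\cD'.
\end{equation}
Put $q=q(v)$ and $v_t=v+tqh$ for $t\in[0,1]$. On $\Delta_j$ the function $\delta_j\circ v_t$ is congruent to $\delta_j\circ v$ modulo $q$, hence divisible by $q$. It has exactly $d_j$ zeros there, so $q(v_t)=q$ for all $t$. Thus $v_t$ is a homotopy of maps
\[
\Delta_j\setminus q^{-1}(0)\longrightarrow O_j\setminus\delta_j^{-1}(0).
\]
If ($\gamma$) holds for $v$, lift this homotopy to the covering. By uniqueness of lifts, the lifted homotopy equals $\hat v_t$ on $\partial\Delta_j$. So ($\gamma$) holds for every $v_t$.

The resulting discs $u_t\in\cD$ depend continuously on $t$, by the maximum principle. They can meet $Z$ only at the roots of $q$. At such a root $z\in\Delta_j$, the point $u_t(z)$ lies in the finite set $X_j\cap p^{-1}(v(z))$, so it does not depend on $t$. Since the roles of $v$ and $v'$ are symmetric, \eqref{inv} follows.

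\emph{Step 4: the product structure.} Division by $q(v)$ gives a unique expression
\[
v=a(v)+q(v)g(v),
\]
where $g(v)\in\cA^n$ and $a(v)$ is a vector of polynomials of degree less than $d$. Both depend holomorphically on $v$, since $g(v)$ is the Fourier projection of $v/q(v)$ to $\cA^n$. Define
\[
r(v)=a(v)+q(v)g(v_0).
\]
Then $r(v_0)=v_0$, and for $v$ near $v_0$ we may apply \eqref{inv} with $v'=r(v)$. In particular $q(r(v))=q(v)$, hence $a(r(v))=a(v)$, and so $r\circ r=r$. The derivative $P$ of $r$ at $v_0$ is therefore a projection. It has finite rank, because $r$ factors through $(q,a)$.

We linearize $r$ by H.~Cartan's formula \cite{car}. Taking $v_0$ as the origin, put
\[
\Psi(v)=Pr(v)+(1-P)(v-r(v)).
\]
The derivative of $\Psi$ at the origin is the identity, and $\Psi\circ r=P\circ\Psi$. Hence $\Psi$ identifies a neighborhood of $v_0$ with a product of balls $B\times E\subset\operatorname{im}P\oplus\ker P$, on which $r$ is the projection to $B$. We shrink $\mathcal U$ so that $p(\mathcal U)\cap\cA^n$ is this neighborhood. By \eqref{inv}, $\cD$ and $\cD'$ correspond to $A\times E$ and $A'\times E$ for certain subsets $A'\subset A\subset B$.

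The loop $\ell_b\in\cH^N$ corresponding to $(b,0)$ depends holomorphically on $b\in B$. By ($\beta$), $A$ is the common zero set of the negative Fourier coefficients of $\ell_b$, so it is analytic. The set $\{(b,z)\in A\times\Delta:\ell_b(z)\in Z\}$ is analytic and contained in $A\times\bigcup_j\Delta_j$. Its projection to $A$ is thus proper, and the image $A'$ is analytic by Remmert's theorem.
\end{proof}

Let $\cD^\circ$ be the set of points of $\cD\setminus\cD'$ near which $\cD$ is a complex submanifold of $\cL$. In a chart as above,
\begin{equation}\label{good}
\cD^\circ=\big(A\setminus(A'\cup A_{\mathrm{sing}})\big)\times E .
\end{equation}
Indeed, where $A\times E$ is a submanifold it is transverse to the slices $B\times\{\mathrm{pt}\}$, so that $A$ is a submanifold there too. Constant loops belong to $\cD^\circ$, because by the maximum principle the nearby discs stay in one coordinate neighborhood in $U$.

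\section{Covers contain no exact Lagrangians}\label{lagr}

In this section we prove Theorem~\ref{noexact}. To simplify the notation, we replace $X$, $Z$ and $\wt U$ by their products with $\C^k$, and $\phi$ by its sum with the squared norm on $\C^k$. The letter $n$ denotes the new dimension. Let $w$ be the last coordinate. The translations $\tau_a\colon w\mapsto w+a$ act on $\wt U$ and change $\pi^*\lambda$ by exact forms. Lengths in $U$ and $\wt U$ are measured in the metric induced from the ambient Euclidean space.

For $u\in\cD$ the function $\phi\circ u$ is subharmonic, since it is smooth and $u^{-1}(Z)$ is finite. As $\phi$ is an exhaustion, discs whose boundaries lie in a given compact set stay in a compact subset of $X$. In particular $\cD$ is closed in $\cL$. For discs in a given compact subset of $X$, Stokes' theorem and strict plurisubharmonicity give a constant $\epsilon>0$ with
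\begin{equation}\label{energy}
\int_{S^1}u^*\lambda=\int_\Delta u^*d\lambda\ \ge\ \epsilon\int_\Delta\|u'\|^2 .
\end{equation}

Suppose that $L\subset\wt U$ is a closed connected exact Lagrangian. Let $\jmath$ be a Weinstein embedding of a closed disc bundle in $T^*L$ into $\wt U$. Put $C=\max|w\circ\jmath|$ and $I=(-C-1,C+1)$.

Choose functions $F_1,F_2,\dots$ spanning a dense subspace of $C^\infty(S^1\times L,\R)$, with $\|F_i\|_{C^i}\le2^{-i}$. Let $\cP$ be a small ball in the real Hilbert space $l^2$. We regard $(a_i)\in\cP$ as the smooth function $F=\sum a_iF_i$. For $s\in I$ and $F\in\cP$ define
\[
\Theta_{s,F}\colon S^1\times L\to\wt U,\qquad
\Theta_{s,F}(\zeta,x)=\tau_{s\bar\zeta}\big(\jmath(s\,d_xF(\zeta,x))\big).
\]
For each $\zeta$ the map $\Theta_{s,F}(\zeta,\cdot)$ is an exact Lagrangian embedding, and for $s=0$ it is the inclusion of $L$. Let $\cB=I\times\cH(L)\times\cP$, and consider the smooth map
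\[
e\colon\cB\to\cL,\qquad e(s,\gamma,F)(\zeta)=\pi\big(\Theta_{s,F}(\zeta,\gamma(\zeta))\big).
\]

The next lemma is the only place where we use that $L$ is embedded in the cover.

\begin{lemma}\label{compact}
Fix $F\in\cP$. Every sequence $(s_m,\gamma_m)$ with $u_m=e(s_m,\gamma_m,F)\in\cD\setminus\cD'$ has a subsequence converging in $I\times\cH(L)$.
\end{lemma}

\begin{proof}
We drop $F$ from the notation. On $S^1$ we have $|w\circ u_m-s_m\bar\zeta|\le C$. The Fourier coefficient of $\bar\zeta$ in $w\circ u_m$ vanishes, so $|s_m|\le C$. We may assume that $s_m\to s\in I$.

Since $u_m$ takes values in $U$, it has a lift $\tilde u_m\colon\overline\Delta\to\wt U$ with $\tilde u_m(\zeta)=\Theta_{s_m}(\zeta,\gamma_m(\zeta))$ on $S^1$. These boundary values lie in a fixed compact set $K\subset\wt U$. Choose $\delta>0$ such that the closed $\delta$-neighborhood of $K$ in $\wt U$ is compact.

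By exactness, $\Theta_s^*\pi^*\lambda=dG_s+H_s\,dt$ on $S^1\times L$, where $\zeta=e^{it}$ and the functions $G_s,H_s$ depend smoothly on $s$. So $\int_{S^1}u_m^*\lambda\le2\pi\max|H_{s_m}|$, and by \eqref{energy} the integrals $\int_\Delta\|u_m'\|^2$ are bounded.

We will use elliptic regularity and compactness for totally real boundary conditions \cite[Appendix B]{ms}: holomorphic maps with bounded first derivatives, values in a compact set, and smoothly converging totally real boundary conditions have a subsequence converging in $C^\infty_{loc}$ up to the boundary. (Boundary conditions that depend on the boundary point are reduced to this case by passing to graphs.) If $R_m=\max\|u_m'\|$ is bounded, this applies to $\tilde u_m$ on a fixed annulus adjacent to $S^1$, and the lemma follows.

Suppose instead that $R_m\to\infty$. The maximum is attained at a point $\zeta_m\in S^1$, and we may assume that $\zeta_m\to\zeta$. On the closed upper half-plane $\mathbb H$ put
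\[
v_m(z)=\tilde u_m(\zeta_me^{iz/R_m}).
\]
Then $\|v_m'\|\le1=\|v_m'(0)\|$, so $v_m$ maps the strip $\{0\le\operatorname{Im}z<\delta\}$ into a fixed compact subset of $\wt U$. After passing to a subsequence, $v_m$ converges in $C^\infty_{loc}$ on this strip. The limit $\tilde v$ maps $\R$ into the exact Lagrangian $L_\infty=\Theta_s(\zeta,L)$. By Montel's theorem we may also assume that $\pi\circ v_m$ converges in $C^1_{loc}(\mathbb H)$ to a holomorphic map $v\colon\mathbb H\to X$. This map is nonconstant, has relatively compact image, and satisfies $\int_{\mathbb H}\|v'\|^2<\infty$.

By the length--area inequality, there are radii $r_i\to\infty$ such that the length $l_i$ of $v$ on the semicircle $|z|=r_i$ tends to zero. For fixed $i$, the length of $v_m$ on this semicircle tends to $l_i$. Therefore the distance \emph{in $\wt U$} between $\tilde v(r_i)$ and $\tilde v(-r_i)$ is at most $l_i$. Write $\pi^*\lambda|_{L_\infty}=dG$. Because $L_\infty$ is compact and embedded in $\wt U$, we get $G(\tilde v(r_i))-G(\tilde v(-r_i))\to0$. Stokes' theorem now gives
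\[
\int_{\mathbb H\cap\{|z|\le r_i\}}v^*d\lambda=G(\tilde v(r_i))-G(\tilde v(-r_i))+O(l_i)\longrightarrow0 .
\]
As in \eqref{energy}, this forces $v$ to be constant, a contradiction.
\end{proof}

The limit in Lemma~\ref{compact} may be a disc through $Z$. To exclude this we count dimensions.

For $b=(s,\gamma,F)\in\cB$, the partial derivative $D_\gamma e$ is an isomorphism onto the space of sections of a totally real subbundle of $e(b)^*TU$ of rank $n$. In a chart given by Proposition~\ref{model}, this subbundle becomes a loop of totally real subspaces of $\C^n$. Its Maslov index $\mu$ is locally constant in $b$. The composition of $D_\gamma e$ with the projection $\cH^n\to\cH^n/\cA^n$ is the operator of a linear Riemann--Hilbert problem, so it is Fredholm of index $n+\mu$ (see \cite[Appendix C]{ms}).

Let $S\subset B$ be a locally closed complex submanifold, and regard $\cS=S\times E$ as a submanifold of $\cL$. If $e(b)\in\cS$, it follows that the operator induced by $D_\gamma e$ with values in $T_{e(b)}\cL/T_{e(b)}\cS$ is Fredholm, of index
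\begin{equation}\label{index}
\ind(b,\cS)=n+\mu-2\operatorname{codim}_\C S .
\end{equation}
The left-hand side does not depend on the chart. By \eqref{good} we may thus define
\[
\cM=\{b\in\cB:\ e(b)\in\cD^\circ,\ \ind(b,\cD^\circ)=n\}.
\]
Let $\overline\cM$ be its closure in $\cB$, and define $\varpi\colon\cB\to\cP\times L$ by $\varpi(s,\gamma,F)=(F,\gamma(1))$.

\begin{lemma}\label{generic}
There is a point $(F,x_0)\in\cP\times L$ such that $\varpi^{-1}(F,x_0)\cap\{s>0\}$ meets $\cM$ in a $1$-manifold and is disjoint from $\overline\cM\setminus\cM$.
\end{lemma}

\begin{proof}
The closed set $e^{-1}(\cD)$ contains $\overline\cM$. As $\cB$ is second countable, we can cover $e^{-1}(\cD)$ by countably many open sets $\mathcal N$, each of which is mapped by $e$ into a chart of Proposition~\ref{model} and has constant $\mu$.

Fix one such $\mathcal N$. Let $A_1$ be the union of those irreducible components of $A$ which have codimension $\mu/2$ in $B$ and are not contained in $A'$. Put $A_2=A_1\cap(A'\cup A_{\mathrm{sing}})$. By \eqref{good} and \eqref{index}, and since $A_1$ is closed in $B$, inside $\mathcal N$ we have
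\[
\cM=e^{-1}\big((A_1\setminus A_2)\times E\big),\qquad
\overline\cM\setminus\cM\subset e^{-1}(A_2\times E).
\]
The analytic set $A_2$ contains no irreducible component of $A_1$. It is therefore a countable union of complex submanifolds of codimension at least $\mu/2+1$. By \eqref{index}, $\overline\cM\setminus\cM$ is covered by countably many sets $e^{-1}(\cS)\cap\mathcal N$ on which
\[
\ind(b,\cS)\le n-2 .
\]

Next we check that $e$ is transverse to every $\cS=S\times E$ at the points with $s>0$. Variations of $\gamma$ give all vector fields along $e(b)$ that are tangent to the Lagrangians. A variation $\dot F$ gives the complementary vector field corresponding to the section $\zeta\mapsto s\,d_x\dot F(\zeta,\gamma(\zeta))$ of $\gamma^*T^*L$. Such sections are dense in the Sobolev norm: take $\dot F$ close to $\sum a_i(\zeta)y_i(x)$, where the $a_i$ are smooth and the $y_i$ are the coordinates of an embedding of $L$ in Euclidean space. Hence $De$ has dense image. Modulo $T\cS$ this image contains a closed subspace of finite codimension, so it is everything.

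Consequently $e^{-1}(\cS)\cap\mathcal N\cap\{s>0\}$ is a separable Hilbert manifold, on which $\varpi$ is a smooth Fredholm map of index $\ind(b,\cS)+1-n$. This index equals $1$ on $\cM$, and it is negative on the manifolds that cover $\overline\cM\setminus\cM$. By the Sard--Smale theorem these countably many maps have a common regular value, which has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{noexact}]
Take $(F,x_0)$ as in Lemma~\ref{generic}, and let
\[
\mathcal C=\cM\cap\varpi^{-1}(F,x_0)\cap\{s\ge0\}.
\]
Suppose that $b=(0,\gamma,F)$ satisfies $e(b)\in\cD$ and $\gamma(1)=x_0$. Since $L$ is exact, \eqref{energy} shows that the disc $e(b)$ is constant. Hence $b$ is the point $b_0$ for which $\gamma\equiv x_0$.

We have $e(b_0)\in\cD^\circ$. In suitable coordinates on $U$, the linearized problem at $b_0$ is the projection $\cH(\R^n)\to\cH^n/\cA^n$. It is surjective, and its kernel consists of the constants. Thus $b_0\in\cM$, and the linearization becomes an isomorphism once the constraint $\gamma(1)=x_0$ is imposed. By the implicit function theorem, $\mathcal C$ is near $b_0$ a half-open interval parametrized by $s\ge0$. Together with Lemma~\ref{generic}, this shows that $\mathcal C$ is a $1$-manifold whose only boundary point is $b_0$.

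By Lemma~\ref{compact}, every sequence in $\mathcal C$ has a subsequence converging to some $b\in\overline\cM\cap\varpi^{-1}(F,x_0)$ with $s\geq0$. If $s=0$, then $b=b_0$. If $s>0$, then $b\in\cM$ by Lemma~\ref{generic}. So $\mathcal C$ is compact. But a compact $1$-manifold has an even number of boundary points. Hence $L$ does not exist.
\end{proof}

\section{CR manifolds are universally tight above dimension three}

Our CR structures are integrable and of hypersurface type. The Levi distribution of a strictly pseudoconvex CR manifold is a contact structure. Links of isolated singularities are examples, and so are all boundaries of compact strictly pseudoconvex complex manifolds. The following filling theorem is due to Boutet de Monvel and Harvey--Lawson, after earlier work of Rossi.

\begin{theorem}[\cite{bdm,hala,ros}]\label{fill}
A closed connected strictly pseudoconvex CR manifold of dimension $2n-1\ge5$ is the boundary of a compact complex space with boundary, smooth near the boundary, whose interior is a Stein space of pure dimension $n$ with finitely many singular points.
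\end{theorem}

\begin{corollary}\label{cr}
Every closed strictly pseudoconvex CR manifold of dimension at least five is universally tight. In particular, so is every holomorphically fillable contact manifold of dimension at least five.
\end{corollary}

\begin{proof}
Let $Y$ be a component of the CR manifold, and let $X$ be the interior of the filling in Theorem~\ref{fill}. Since $X$ is Stein with finitely many singular points, it embeds as a closed analytic subset of some $\C^N$ \cite{nar}. Let $Z$ be its singular set.

Choose a defining function $\rho$ for $Y$, negative on $X$, and a number $\eta>0$ such that $\{\rho\ge-3\eta\}$ is a smooth collar on which $\rho$ is strictly plurisubharmonic and has no critical points. Let $\chi$ be a smooth convex function which vanishes on $(-\infty,-2\eta]$ and has positive derivative elsewhere. Then $\chi\circ\rho$ is plurisubharmonic and vanishes near $Z$, so it extends to a smooth function on $\C^N$. Put
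\[
\phi=\chi\circ\rho+\epsilon\|\cdot\|^2,\qquad c=\chi(-\eta).
\]
For $\epsilon>0$ the function $\phi$ is strictly plurisubharmonic on $X$, and $X\cap\{\phi\le c\}$ is compact. For small $\epsilon$, the level set $M=X\cap\{\phi=c\}$ is regular and $C^\infty$-close to $\{\rho=-\eta\}$. By Gray's stability theorem $M$ is contactomorphic to $Y$, and Theorem~\ref{main}(b) applies.
\end{proof}

\begin{remark}
By Remark~\ref{sharp}, Corollary~\ref{cr} fails in dimension three, even for Stein fillable manifolds. Links are therefore special among pseudoconvex boundaries in dimension three, whereas in higher dimensions universal tightness follows from the integrability of the CR structure alone.
\end{remark}

We end with examples in which finite covers give no information.

\begin{theorem}[\cite{kk}]\label{kkthm}
Every finitely presented group is the fundamental group of the link of an isolated complex singularity of dimension three.
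\end{theorem}

\begin{corollary}
There are Milnor fillable contact $5$-manifolds with infinite fundamental group and no nontrivial connected finite cover. They are universally tight.
\end{corollary}

\begin{proof}
Higman's group
\[
\langle a_1,a_2,a_3,a_4\mid a_{i+1}^{-1}a_ia_{i+1}=a_i^2,\ i\in\mathbb Z/4\rangle
\]
is infinite and has no proper subgroup of finite index \cite{hig}. Apply Theorem~\ref{kkthm} to this group, and then Theorem~\ref{main}(a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ale} H. Alexander, \emph{Gromov's method and Bennequin's problem}, Invent. Math. 125 (1996), 135--148.

\bibitem{bem} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015), 281--361.

\bibitem{bdm} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy--Riemann induites formelles}, S\'eminaire Goulaouic--Lions--Schwartz 1974--1975, Exp. 9.

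\bibitem{bv} D. Burghelea and A. Verona, \emph{Local homological properties of analytic sets}, Manuscripta Math. 7 (1972), 55--66.

\bibitem{car} H. Cartan, \emph{Sur les r\'etractions d'une vari\'et\'e}, C. R. Acad. Sci. Paris S\'er. I Math. 303 (1986), 715.

\bibitem{cmp} R. Casals, E. Murphy and F. Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019), 563--604.

\bibitem{cnp} C. Caubel, A. N\'emethi and P. Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact 3-manifolds}, Topology 45 (2006), 673--689.

\bibitem{dri} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{em} Y. Eliashberg and E. Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013), 1483--1514.

\bibitem{gompf} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998), 619--693.

\bibitem{gra} H. Grauert, \emph{Charakterisierung der holomorph vollst\"andigen komplexen R\"aume}, Math. Ann. 129 (1955), 233--259.

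\bibitem{gk} M. Grinberg and D. Kazhdan, \emph{Versal deformations of formal arcs}, Geom. Funct. Anal. 10 (2000), 543--555.

\bibitem{gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{gr} R. Gunning and H. Rossi, \emph{Analytic functions of several complex variables}, Prentice-Hall, 1965.

\bibitem{hl} H. Hamm and L\^e D. T., \emph{Lefschetz theorems on quasi-projective varieties}, Bull. Soc. Math. France 113 (1985), 123--142.

\bibitem{hala} F. R. Harvey and H. B. Lawson, \emph{On boundaries of complex analytic varieties, I}, Ann. of Math. 102 (1975), 223--290.

\bibitem{hig} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951), 61--64.

\bibitem{is} S. Ivashkovich and V. Shevchishin, \emph{Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. 136 (1999), 571--602.

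\bibitem{kk} M. Kapovich and J. Koll\'ar, \emph{Fundamental groups of links of isolated singularities}, J. Amer. Math. Soc. 27 (2014), 929--952.

\bibitem{lo} Y. Lekili and B. Ozbagci, \emph{Milnor fillable contact structures are universally tight}, Math. Res. Lett. 17 (2010), 1055--1063.

\bibitem{ms} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, Amer. Math. Soc. Colloq. Publ. 52, 2004.

\bibitem{mil} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton Univ. Press, 1968.

\bibitem{moh} K. Mohnke, \emph{Lagrangian embeddings and holomorphic discs in the complement of complex hypersurfaces}, arXiv:math/9812019.

\bibitem{mur} E. Murphy, \emph{Closed exact Lagrangians in the symplectization of contact manifolds}, arXiv:1304.6620.

\bibitem{nar} R. Narasimhan, \emph{Imbedding of holomorphically complete complex spaces}, Amer. J. Math. 82 (1960), 917--934.

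\bibitem{nie} K. Niederkr\"uger, \emph{The plastikstufe -- a generalization of the overtwisted disk to higher dimensions}, Algebr. Geom. Topol. 6 (2006), 2473--2508.

\bibitem{pp} P. Popescu-Pampu, \emph{On the cohomology rings of holomorphically fillable manifolds}, Singularities II, Contemp. Math. 475 (2008), 169--188.

\bibitem{ros} H. Rossi, \emph{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965, 242--256.

\bibitem{ssz} W. Schmaltz, S. Suhr and K. Zehmisch, \emph{Non-fillability of overtwisted contact manifolds via polyfolds}, arXiv:2011.02249.

\end{thebibliography}

\end{document}
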